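\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newenvironment{proof}{\noindent {\it Proof.}\ }{\ \rule{1mm}{2mm}\medskip}

\newcommand{\z}{\mathbb Z}
\newcommand{\zp}{{\mathbb Z}/p{\mathbb Z}}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{On the $3k-4$ conjecture for distinct summands in $\zp$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider subsets $A,B$ of $\zp$ with
$$|A+B|\le |A|+|B|+m.$$
Suppose that $A$, $B$ and the complement of $A+B$ each have at least $(1+\varepsilon)m+4$ elements, that $m\le(1/5-\varepsilon)p$, and that the prime $p$ is large. We show that $A$ and $B$ lie in progressions with a common difference, of lengths $|A|+m+1$ and $|B|+m+1$. The size hypothesis is asymptotically best possible, and by itself forces $m<p/4$. Under this hypothesis the conclusion was known only for $m<10^{-1000}p$. In compact connected abelian groups we obtain the corresponding statement with no $\varepsilon$.
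\end{abstract}

\section{Introduction}
\subsection{Context and main results}

Freiman's $3k-4$ Theorem describes the sets of integers whose sum is small. We shall use the following version for two sets, which combines results of Freiman, Lev and Smeliansky, Stanchescu, and Bardaji and Grynkiewicz; see \cite[Theorem 7.1]{Gbook}.

\begin{theorem}\label{thm:z}
Let $A,B\subset\z$ be finite and nonempty, with $|A+B|\le |A|+|B|+m$ and $|A|,|B|\ge m+4$. There are progressions $P_A\supset A$, $P_B\supset B$ and $Q\subset A+B$, with a common difference, such that
$$|P_A|\le |A|+m+1,\qquad |P_B|\le |B|+m+1,\qquad |Q|\ge |A|+|B|-1.$$
\end{theorem}

Let $p$ be a prime. For $X\subset\zp$ and $d\ne0$, write $\ell_d(X)$ for the least length of a progression of difference $d$ that contains $X$. Hamidoune, Serra and Z\'emor \cite{HSZ} proposed the following analogue of Theorem~\ref{thm:z}.

\begin{conjecture}\label{conj}
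Let $m\ge 0$ and let $A,B\subset\zp$ satisfy $|A|\ge m+3$, $|B|\ge m+4$ and $|A+B|\le |A|+|B|+m\le p-(m+4)$. Then $\ell_d(A)\le |A|+m+1$ and $\ell_d(B)\le |B|+m+1$ for some $d$.
\end{conjecture}

The case $m=0$ is due to Hamidoune and R{\o}dseth \cite{HR}, and the case $m=1$, $p\ge53$, is the main result of \cite{HSZ}. An example of Candela, Serra and Spiegel \cite{CSS} shows that the additive constants need a small correction when $p=4m+11$; see \cite{Ghigh} for the amended statement.

Most later work concerns $A=B$, see \cite{GR,SZ,CGG,LS}. For distinct summands there are two kinds of results. In the first, $m$ is a small fraction of the sizes of the sets. Grynkiewicz \cite{Ghigh} proved the conjecture for $m\le 0.01\min(|A|,|B|)-3$, and replaced $0.01$ by $0.0527$ when $|A+B|\le p-9(m+3)$. In the second, $m$ may be nearly as large as the sets, but must be tiny compared with $p$. The following is contained in \cite[Theorem 21.8]{Gbook}; see also \cite[Section 2]{CR}. The constant obtained there is smaller than $10^{-1000}$.

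\begin{theorem}\label{thm:gryn}
There is $c_0>0$ with the following property. Let $0\le m\le c_0p-3$ and $|A+B|\le |A|+|B|+m$. If $A$, $B$ and the complement of $A+B$ each have at least $m+4$ elements, then $\ell_d(A)\le |A|+m+1$ and $\ell_d(B)\le |B|+m+1$ for some $d$.
\end{theorem}

The hypotheses of Conjecture \ref{conj} imply $m<p/4$. We prove its asymptotic form for all $m$ up to $p/5$.

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$, let $p>p_0(\varepsilon)$ be prime, and let $0\le m\le (1/5-\varepsilon)p$. Suppose that $A,B\subset\zp$ satisfy
$$|A+B|\le |A|+|B|+m,\qquad \min(|A|,\,|B|,\,p-|A+B|)\ge(1+\varepsilon)m+4.$$
Then there is $d$ such that
$$\ell_d(A)\le |A|+m+1\quad\mbox{and}\quad \ell_d(B)\le |B|+m+1,$$
and $A+B$ contains a progression of difference $d$ and length $|A|+|B|-1$.
\end{theorem}

The factor $1+\varepsilon$ cannot be lowered below $1$: take for $B$ an interval of length $m+2$ and for $A$ the union of two distant intervals. Theorem~\ref{thm:main} does not settle Conjecture~\ref{conj}. Besides the loss of $\varepsilon$, it leaves open the range $p/5\le m<p/4$.

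The continuous form of the problem goes back to Bilu's work on the $(\alpha+2\beta)$-inequality \cite{Bilu}. There the $\varepsilon$ disappears.

\begin{theorem}\label{thm:compact}
Let $G$ be a compact connected abelian group with Haar probability measure $\mu$, and let $0\le\rho<1/5$. Let $A,B\subset G$ be compact sets with
$$\mu(A+B)\le\mu(A)+\mu(B)+\rho,\qquad \min(\mu(A),\,\mu(B),\,1-\mu(A+B))>\rho.$$
Then some continuous surjective homomorphism $G\to\mathbb R/\z$ maps $A$ and $B$ into closed arcs of lengths $\mu(A)+\rho$ and $\mu(B)+\rho$.
\end{theorem}

On the circle this was proved by Candela and de Roton \cite{CR} for $\rho<c_0$.

\subsection{Methodology: trios, focal points and plan of the paper}

Following \cite{BDM}, a {\it trio} is a triple $(A,B,C)$ of nonempty subsets of $\zp$ with $0\notin A+B+C$. We write $a,b,c$ for the three cardinalities, and call
$$r=p-a-b-c$$
the {\it deficit}. Thus $|A+B|\le a+b+r$, and $r\ge-1$ by the Cauchy--Davenport Theorem. We say that the trio is {\it compressed} if there is $d$ such that $\ell_d(X)\le |X|+r+1$ for $X=A,B,C$. Theorems \ref{thm:main} and \ref{thm:compact} will follow from the next statement, which holds for every prime.

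\begin{theorem}\label{thm:few}
Let $(A,B,C)$ be a trio of deficit $r$. Suppose that each of its sets is a union of at most $n$ intervals and has at least $r+4n+1$ elements. Then the trio is compressed if one of the following holds:
\begin{itemize}
\item[(i)] $\max(a,b,c)>2r+6n$,
\item[(ii)] $p>5r+16n$.
\end{itemize}
\end{theorem}

The proof of (i) is geometric, and has three steps.

\begin{itemize}
\item {\bf Step 1.} Encode the trio as an alternating trilinear form on a vector bundle over $\PP^1$, of rank at most $3n$, with poles at the $p$-th roots of unity.
\item {\bf Step 2.} Show that the contractions of this form lose rank along a variety of codimension $3$, whose fibres are unions of products of three hypersurfaces. This uses only that the three sets are larger than the deficit.
\item {\bf Step 3.} When one set is large, show that the hypersurfaces attached to the other two are hyperplanes. They trace out an algebraic curve of low degree, which lifts the two sets to $\z$.
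\end{itemize}

The use of Chebotarev's theorem on roots of unity comes from Tao's proof of the Cauchy--Davenport Theorem \cite{Tao}. The idea that a small product of linear spaces should come from a curve belongs to Castelnuovo theory, and was brought into additive combinatorics by Bachoc, Serra and Z\'emor \cite{BSZ} and by Bachoc, Couvreur and Z\'emor \cite{BCZ}. Focal points of families of linear spaces are classical; for families defined by an alternating trilinear form see \cite{DFMR}.

Section \ref{sec:comp} contains the additive lemmas and derives (ii) from (i). Sections \ref{sec:form}, \ref{sec:focal} and \ref{sec:large} carry out the three steps. Theorems \ref{thm:main} and \ref{thm:compact} are proved in Section \ref{sec:main}.

\section{Compression of trios}\label{sec:comp}

We first check that compression survives small changes of a trio.

\begin{lemma}\label{lem:rect}
Let $(A,B,C)$ be a trio with $a,b,c\ge r+4$. If $\ell_d(A)+\ell_d(B)\le p$ for some $d$, then the trio is compressed.
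\end{lemma}

\begin{proof}
After a dilation, $A$ and $B$ lift to sets of integers whose sum maps bijectively onto $A+B$. Apply Theorem \ref{thm:z}. The set $-C$ avoids the image of $Q$, whose complement is a progression of length at most $p-a-b+1=c+r+1$.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $(A,B,C)$ be a trio and let $A_0\subset A$, $B_0\subset B$, $C_0\subset C$ form a trio of deficit $r_0$, with cardinalities $a_0,b_0,c_0\ge r_0+4$. If one of these two trios is compressed, so is the other.
\end{lemma}

\begin{proof}
If $(A,B,C)$ is compressed, then $\ell_d(A_0)+\ell_d(B_0)\le a+b+2r+2\le p$, and Lemma \ref{lem:rect} applies.

Conversely, let $(A_0,B_0,C_0)$ be compressed, say with $d=1$. Then $B_0+C_0$ may be computed in $\z$. Since $\ell_1(B_0)\le 2b_0-3$, the set $B_0$ has two consecutive elements. By Theorem \ref{thm:z}, $B_0+C_0$ therefore contains an interval of length $b_0+c_0-1$. As $-A$ avoids it, $\ell_1(A)\le a_0+r_0+1$. Likewise $\ell_1(B)\le b_0+r_0+1$, and Lemma \ref{lem:rect} applies again.
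\end{proof}

The next argument uses Kemperman's union and intersection transform.

\begin{lemma}\label{lem:move}
In Theorem \ref{thm:few}, case (i) implies case (ii).
\end{lemma}

\begin{proof}
Suppose that (ii) fails for some $r$ and $n$. Consider all uncompressed trios of deficit at most $r$ whose sets are unions of at most $n$ intervals and have at least $r+4n+1$ elements. Choose one that maximises $a+b+c$ and, subject to this, $a^2+b^2+c^2$.

Suppose that two of its sets, say $A$ and $B$, have more than $r+5n$ elements. Let them consist of $n_A$ and $n_B$ maximal intervals. Replace $(A,B)$ by
$$\big(A\cup(A+1),\ B\cap(B-1)\big)\qquad\mbox{or}\qquad\big(A\cap(A+1),\ B\cup(B-1)\big).$$
Both choices give trios, and no set acquires more intervals. The new cardinalities are $(a+n_A,b-n_B)$ and $(a-n_A,b+n_B)$. Each new trio shares with the old one a subtrio of deficit at most $r+n$, so it is uncompressed by Lemma \ref{lem:sub}. If $n_A\ne n_B$, one choice increases $a+b$. If $n_A=n_B$, both preserve $a+b$ and one increases $a^2+b^2$. This contradicts our choice.

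Hence two of the sets have at most $r+5n$ elements. The third has at least $p-3r-10n>2r+6n$, contradicting (i).
\end{proof}

\section{An alternating form attached to a trio}\label{sec:form}

In Sections \ref{sec:form} to \ref{sec:large}, $(A,B,C)$ is a trio whose sets are unions of at most $n$ intervals and have at least $r+4n+1$ elements. We put
$$s=r+3n+1,$$
so that $s\le |X|-n$ and $|X|\le p-s$ for $X=A,B,C$. We work over $\C$. The coordinate on $\PP^1$ is $t$, the sheaf of differentials is $\Omega$, and $\Gamma$ is the group of $p$-th roots of unity. The word {\it general} means outside a proper algebraic subset, and {\it almost every} refers to Lebesgue measure.

Split $X$ into its $n_X$ maximal intervals and lift each of them to an interval $I$ of $\z$. The Laurent polynomials with exponents in $I$ are the global sections of the line bundle $\mathcal O(\max I\cdot[\infty]-\min I\cdot[0])$, of degree $|I|-1$. Let $\cV_X$ be the direct sum of these line bundles and let $V_X=H^0(\cV_X)$, so that $\dim V_X=|X|$. Let $V_X^-\subset V_X$ be the subspace obtained by omitting the top exponent of each interval. Note that $tV_X^-\subset V_X$.

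Over $\C^*$ the bundle $\cV_X$ is trivial, with fibre $F_X=\C^{n_X}$. Let $e_X:F_X\to\C$ be the sum of the coordinates. We write $\cV$, $V$, $V^-$, $F$ and $e:F\to\C^3$ for the direct sums over $X=A,B,C$.

Chebotarev's theorem says that every minor of the matrix $(P^i)$, $P\in\Gamma$, $i\in\zp$, is nonzero \cite{Tao}. We need three consequences.
\begin{itemize}
\item[(C1)] If $0\neq x\in V_X$, then $e_X(x(P))=0$ for fewer than $|X|$ points $P\in\Gamma$.
\item[(C2)] Any $|X|-n$ of the forms $x\mapsto e_X(x(P))$, $P\in\Gamma$, are independent on $V_X^-$. The same holds for small perturbations of these forms.
\item[(C3)] Let $D\subset\Gamma$, $|D|=s$. For $P\in D$, let $t_P$ be close to $P$ and let $\varphi_P:F\to\C^3$ be close to $e$. Then the sheaf $\cN\subset\cV$ defined by the conditions $\varphi_P(\eta(t_P))=0$ is generated by its global sections.
\end{itemize}
For (C3), observe that $V^-\to(\C^3)^D$ is onto by (C2). Hence $H^1(\cN(-1))=0$, and $\cN$ is a sum of line bundles of nonnegative degree.

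Let $I,J,K$ be lifted intervals of $A,B,C$. Since $0\notin A+B+C$, the interval $I+J+K$ lies strictly between two consecutive multiples $pN_{IJK}$ and $pN_{IJK}+p$ of $p$. Therefore
$$T(x,y,z)=\sum_{I,J,K}x_Iy_Jz_K\,t^{-pN_{IJK}}\,\frac{p\,dt}{t(t^p-1)}$$
is regular at $0$ and $\infty$, and defines a map $\cV_A\otimes\cV_B\otimes\cV_C\to\Omega(\Gamma)$. Let $\Phi:\Lambda^3\cV\to\Omega(\Gamma)$ be its alternating extension,
$$\Phi(\eta^1,\eta^2,\eta^3)=\sum_{\pi\in S_3}\mathrm{sgn}(\pi)\,T\big(\eta_A^{\pi(1)},\eta_B^{\pi(2)},\eta_C^{\pi(3)}\big).$$
Its residue at $P\in\Gamma$ is $\det(e\eta^1,e\eta^2,e\eta^3)$, evaluated at $P$. Over $\C^*\setminus\Gamma$ we trivialise $\Omega$ by $dt$, and view $\Phi$ as a family of trilinear forms on $F$.

For $t\in\C^*\setminus\Gamma$ and $v\in F$, put $\omega_v=\Phi(v,\cdot,\cdot)$. Let $2k$ be the largest rank of these forms and let $U_0$ be the set of $(t,v)$ where it is attained. On $U_0$, let $R=R(t,v)$ be the kernel of $\omega_v$. It contains $v$. As a rational map to a Grassmann bundle, $R$ extends to an open subset $U$ of the total space of $\cV$ whose complement has codimension at least~$2$.

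For $(t,v)\in U$ and $\xi\in R$, let $\Theta_\xi\eta\in\cV_t/R$ be the image of $\xi$ under the derivative of $R$ in the direction $\eta\in\cV_t$. Differentiating $\Phi(v,\xi,\cdot)=0$ on $U_0$ gives
\begin{equation}\label{eq:theta}
\omega_v(\Theta_\xi\eta,\eta')=\Phi(\xi,\eta,\eta').
\end{equation}
Taking $\eta'\in R$ we see that $\Phi(R,R,\cdot)=0$. Hence $\Theta_\xi$ vanishes on $R$, first on $U_0$ and then on $U$ by continuity. Thus $\Theta_\xi$ is an endomorphism of $\cV_t/R$, regular over all of $U$. By \eqref{eq:theta} its characteristic polynomial is the square of the monic polynomial
$$f_\xi(\mu)=\Pf(\omega_{\mu v-\xi})/\Pf(\omega_v),$$
the Pfaffians being taken on $\cV_t/R$.

Let $\Delta\subset\C^*$ be a set of $s$ points. We call a section $v\in V$ {\it good outside $\Delta$} if
\begin{itemize}
\item $(t,v(t))$ lies in $U$ for all $t\in\PP^1\setminus\Delta$, and in $U_0$ for general $t$;
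\item the three coordinates of $e(v(P))$ are nonzero for all $P\in\Gamma\setminus\Delta$.
\end{itemize}
For such a section, let $\cR\subset\cV$ be the kernel subbundle of $\omega_v$. For $\xi\in H^0(\cR)$, the endomorphism $\Theta_\xi$ of $\cV/\cR$ is regular outside $\Delta$. Taking residues at $P\in\Gamma\setminus\Delta$, in $\omega_v(\xi,\cdot)=0$ and in \eqref{eq:theta}, we find a number $\theta_P$ such that, at $P$,
\begin{equation}\label{eq:gamma}
e\xi=\theta_P\,ev,\qquad e(\Theta_\xi\eta)\equiv\theta_P\,e\eta \pmod{ev}.
\end{equation}
In particular $\theta_P$ is an eigenvalue of $\Theta_\xi$ at $P$.

The residues of $\omega_v$ have rank at most $2$, so its Pfaffian has at most simple poles. We regard it as a nonzero section $\Pf_v$ of $\det(\cV/\cR)^{-1}\otimes\Omega^k(\Gamma)$.

\begin{lemma}\label{lem:pole}
Let $v$ be good outside $\Delta$, and suppose that $\Pf_v$ vanishes on $\Delta$. Then there is $\xi\in H^0(\cR)$ such that a coefficient of $f_\xi$ has a pole in $\Delta$.
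\end{lemma}

\begin{proof}
The line bundle carrying $\Pf_v$ has degree $p-\chi(\cV/\cR)$, and this degree is at least $s$. Since $\chi(\cV)=p-r$, we obtain
$$h^0(\cR)\ge\chi(\cR)\ge s-r=3n+1>\mathrm{rank}\,\cR.$$
So there is $\xi\ne0$ such that both $\xi$ and $t\xi$ are sections of $\cR$. If $f_\xi$ has no pole in $\Delta$, then the characteristic polynomials of $\Theta_\xi$ and of $\Theta_{t\xi}=t\Theta_\xi$ are regular on $\PP^1$, hence constant. It follows that $\Theta_\xi$ is nilpotent. By \eqref{eq:gamma}, $e\xi$ then vanishes at $p-s$ or more points of $\Gamma$, contradicting (C1).
\end{proof}

\section{The focal variety}\label{sec:focal}

Consider the vector bundle $\{(t,v,\zeta):\ (t,v)\in U_0,\ \zeta\in R(t,v)\}$. The function $\Pf(\omega_\zeta)/\Pf(\omega_v)$ on it is homogeneous of degree $k$ in $\zeta$, and equals $1$ at $\zeta=v$. We call its zero set the {\it focal hypersurface}. It has at most $k$ irreducible components. Each of them dominates $U_0$ and is stable under scaling of $\zeta$. Put $\Lambda=\ker e\subset F$.

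\begin{proposition}\label{prop:Z}
The focal hypersurface has a component $H$ such that the closure $Z\subset\C^*\times F$ of $\{(t,\zeta):(t,v,\zeta)\in H\}$ has the following properties.
\begin{itemize}
\item[(i)] $Z$ has codimension $3$, and contains $\{P\}\times\Lambda$ for every $P\in\Gamma$.
\item[(ii)] At a general point $(t,\zeta)$ of $Z$ the form $\omega_\zeta$ has rank $2k-2$. Let $K$ be its kernel, and let $\varphi$ be the projection of the tangent space of $\C^*\times F$ onto the normal space of $Z$. Then $\varphi|_K$ is onto. Moreover the normal space has a volume form such that the derivative of $\omega$ in any direction $h$ restricts on $K$ to $\vol(\varphi h,\varphi\,\cdot,\varphi\,\cdot)$. In particular,
\begin{equation}\label{eq:vol}
\Phi(\eta,\kappa,\kappa')=\vol(\varphi\eta,\varphi\kappa,\varphi\kappa')\qquad(\eta\in F,\ \kappa,\kappa'\in K).
\end{equation}
\end{itemize}
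\end{proposition}

\begin{proof}
Choose $D\subset\Gamma$ with $|D|=s$, and let $\cN$ be the sheaf of (C3) for $t_P=P$ and $\varphi_P=e$. Let $v$ be a general section of $\cN$. Since $\cN$ is globally generated, $v$ is good outside $D$, and $v(P)$ is a general point of $\Lambda$ for each $P\in D$. The form $\omega_v$ has no pole on $D$, so the section $\Pf_v$ vanishes there. By Lemma~\ref{lem:pole}, some $f_\xi$ has a pole at a point $P\in D$.

We claim that this pole is simple. The space $H^0(\cR)$ is the kernel of a linear map that depends linearly on $v$, and $v$ is general. So for $\eta\in H^0(\cN)$, the section $\xi$ extends to a family of solutions of $\Phi(v+\epsilon\eta,\xi_\epsilon,\cdot)=0$. The derivative of this family is a global section of $\cV$ representing $\Theta_\xi\eta$. Hence $\Theta_\xi$ is regular on the image of $\cN$ in $\cV/\cR$, which has colength at most $3$ at $P$. Therefore $f_\xi^2$ has a pole of order at most $3$, and the claim follows.

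Near $P$, the polynomial $f_\xi$ has an unbounded root $\theta(t)$, given by a Puiseux series. The pole orders of its conjugates add up to a positive integer, while those of all unbounded roots add up to $1$. So $\theta$ is a simple root. The points $(t,v(t),v(t)-\xi(t)/\theta(t))$ lie on a component $H$ of the focal hypersurface, and their last coordinate tends to $v(P)$. There are only finitely many pairs $(P,H)$. Hence one pair occurs for a Zariski dense set of $v$, and the corresponding $Z$ contains $\{P\}\times\Lambda$.

Up to a common factor, the coefficients of $\Phi$ depend only on $t^p$. So $\Gamma$ permutes the components of the focal hypersurface, by multiplying $t$. There are at most $k<p$ of them, and $p$ is prime, so each is fixed. Thus $Z$ contains $\{P\}\times\Lambda$ for all $P\in\Gamma$. As $Z$ is irreducible and dominates $\C^*$, its codimension is at most $3$.

Since $\theta$ is simple, $0$ is a simple root of $f_\zeta$ at a general point $(t,v,\zeta)$ of $H$. The generalised kernel of $\Theta_\zeta$ is then a plane on which $\omega_v$ is nondegenerate. By \eqref{eq:theta}, $\Theta_\zeta$ is scalar on this plane, hence zero. So $K/R$ is this plane. This shows that $\omega_\zeta$ has rank $2k-2$ and, since $v\in K$, that $\Phi|_K\ne0$.

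Consider the linear map that sends a direction $h$ to the derivative of $\omega$ along $h$, restricted to $K$. It kills the tangent space of $Z$, since the rank of $\omega$ is locally constant on $Z$. On $K$ it is the contraction with the nonzero alternating form $\Phi|_K$, which has rank at least $3$. Therefore $Z$ has codimension exactly $3$, $\varphi|_K$ is onto, and $\Phi|_K$ is the pullback of a volume form. This gives (ii).
\end{proof}

We next construct sections that meet $Z$ in $s$ general points. Fix a projection $\pi:F\to\Lambda$ that respects the three summands. By a {\it chart at $P\in\Gamma$ centred at $\lambda\in\Lambda$} we mean an integer $\nu\ge1$ and a holomorphic germ $g:(\C\times\Lambda,(0,\lambda))\to\C^3$, with $g(0,\cdot)=0$, such that
$$e\zeta=g(\tau,\pi\zeta)\quad\Longrightarrow\quad(P+\tau^\nu,\zeta)\in Z.$$
Charts exist for general $\lambda$. Indeed, take a general point of a divisor above $\{P\}\times\Lambda$ in the normalisation of $Z$. It is a smooth point, at which $\pi\zeta$ and a suitable root $\tau$ of $t-P$ are local coordinates.

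Let $D\subset\Gamma$ with $|D|=s$. Let $v^0\in V$ be such that, for every $P\in D$, $v^0(P)$ is the centre of a given chart $(\nu_P,g_P)$ at $P$. Let $M$ be the set of pairs $(v,\tau)\in V\times\C^D$ near $(v^0,0)$ that satisfy
\begin{equation}\label{eq:M}
e(v(t_P))=g_P\big(\tau_P,\pi v(t_P)\big),\qquad t_P=P+\tau_P^{\nu_P}\qquad(P\in D).
\end{equation}
By (C2) and the implicit function theorem, $M$ is a manifold and $\tau:M\to\C^D$ is a submersion. We take $M$ small and connected. Write $\varphi_P$ for the normal projection at $(t_P,v(t_P))\in Z$, and let $q_P$ be the image under $\varphi_P$ of the tangent vector $(1,v'(t_P))$ to the graph of $v$.

\begin{lemma}\label{lem:id}
For almost every $(v,\tau)\in M$ the following holds. The section $v$ is good outside $\Delta=\{t_P:P\in D\}$, a set disjoint from $\Gamma$. Each $(t_P,v(t_P),q_P)$ is a general point of the normal bundle of $Z$. There are $\xi\in H^0(\cR)$ and numbers $\sigma_P$, not all zero, such that $\varphi_P(\xi(t_P))=\sigma_Pq_P$ and, for all $\eta,\eta'\in V$,
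\begin{equation}\label{eq:id}
\sum_{P\in D}\sigma_P^2\vol\big(q_P,\varphi_P\eta(t_P),\varphi_P\eta'(t_P)\big)
+\sum_{Q\in\Gamma}\theta_Q^2\det\big(ev(Q),e\eta(Q),e\eta'(Q)\big)=0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\tau$ with nonzero coordinates. The tangent space to the fibre $M_\tau$ is $H^0(\cN)$, for a sheaf $\cN$ as in (C3). Hence $(v,t)\mapsto(t,v(t))$ is a submersion from $M_\tau\times(\PP^1\setminus\Delta)$ to the total space of $\cV$. Since the complement of $U$ has codimension at least $2$, almost every $v\in M_\tau$ is good outside $\Delta$. The fibre of $\cN$ at $t_P$ records the value of a section and the normal component of its derivative. So the map from $M$ to the normal bundle of $Z$ is also a submersion where all $\tau_P\ne0$. This proves the first two assertions.

We now work near $t_P$, and drop the index $P$ from $\varphi$, $q$ and $\sigma$. Split $\cV$ into two summands orthogonal for $\omega_v$: one of rank $2k-2$, on which $\omega_v$ is nondegenerate, and a summand $\cK$ whose fibre at $t_P$ is $K$. By Proposition~\ref{prop:Z},
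$$\omega_v|_{\cK}=(t-t_P)\,\omega',\qquad \omega'(t_P)=\vol(q,\varphi\,\cdot,\varphi\,\cdot).$$
The form $\omega'$ has constant rank $2$, and its kernel is $\cR$. Thus $\Pf_v$ vanishes at $t_P$, and the fibre of $\cR$ there is $\{\kappa\in K:\varphi\kappa\in\C q\}$.

Let $\xi$ be given by Lemma \ref{lem:pole} and write $\varphi(\xi(t_P))=\sigma q$. Apply \eqref{eq:theta} with $\eta'$ in each of the two summands, and use \eqref{eq:vol}. We find that $\Theta_\xi\eta$ has at most a simple pole at $t_P$. Its residue lies in the fibre of $\cK/\cR$, which $\varphi$ identifies with the normal space modulo $q$, and it equals $\sigma\varphi\eta$ there. In particular $\Theta_\xi$ is regular at $t_P$ if $\sigma=0$. So the $\sigma_P$ are not all zero.

Finally, $\Phi(\xi,\Theta_\xi\eta,\eta')$ is a well defined rational differential on $\PP^1$, because $\Phi(\cR,\cR,\cdot)=0$. It is regular outside $\Delta\cup\Gamma$. By \eqref{eq:vol} and \eqref{eq:gamma}, its residues are the terms of \eqref{eq:id}.
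\end{proof}

Our first use of \eqref{eq:id} is to separate the three sets.

\begin{proposition}\label{prop:product}
For general $t$, every component of the fibre $Z_t\subset F$ is a product of three irreducible cones, which are hypersurfaces of $F_A$, $F_B$ and $F_C$.
\end{proposition}

\begin{proof}
It is enough to show that $\dim\varphi(F_X)\le1$ at a general point of $Z$, for $X=A,B,C$. Indeed the tangent space of $Z_t$ is then a direct sum of three hyperplanes. The three projections of a component are therefore dense in hypersurfaces, and the component is their product, by dimension. By symmetry we take $X=A$.

Build $M$ from a general $v^0$ subject to $e(v^0(P))=0$ for $P\in D$. Take $(v,\tau)$ as in Lemma \ref{lem:id}, very close to $(v^0,0)$. Put $D'=\{P:\sigma_P\ne0\}$, and let $N_P$ be the normal space at $(t_P,v(t_P))$ modulo $q_P$. The forms $\sigma_P^2\vol(q_P,\cdot,\cdot)$ make $\bigoplus_{P\in D'}N_P$ a symplectic space of dimension $2|D'|$. Let $L^-\subset L$ be the images in it of $V_A^-\subset V_A$. The second sum in \eqref{eq:id} vanishes for $\eta,\eta'\in V_A$. So $L$ is isotropic, and $\dim L\le|D'|$.

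We claim that $\dim L^-\ge|D'|$. By (C2), it suffices to find on each $N_P$ a linear form whose pullback to $F_A$ is $e_A+O(\tau_P)$. Drop the index $P$, and use the chart to identify the normal space with $\C^3$. Then
$$\varphi|_F=e-d_\lambda g\circ\pi,\qquad q=\varphi(v')-\frac{\partial_\tau g}{\nu\tau^{\nu-1}}.$$
Let $j$, with $1\le j\le\infty$, be the order in $\tau$ of the coordinate $g_B$. On $F_A$ we have $\varphi_A=e_A+O(\tau)$ and $\varphi_B=O(\tau^j)$. Also $q_A=O(\tau^{1-\nu})$. By (C3), the value of $v^0$ at $P$ and the image under $e$ of its derivative are general, so $q_B$ has order of magnitude exactly $|\tau|^{\min(0,j-\nu)}$. Hence $\varphi_A-(q_A/q_B)\varphi_B$ is the required form.

Thus $L^-=L$. Since $tV_A^-\subset V_A$, the space $L$ is stable under the operator that multiplies $N_P$ by $t_P$. The $t_P$ are distinct, so $L$ is a direct sum of subspaces of the planes $N_P$. Each of these is isotropic. Therefore, for $P\in D'$, the space $\varphi_P(F_A)+\C q_P$ is not the whole normal space. As $D'\neq\emptyset$ and $q_P$ is general, $\dim\varphi_P(F_A)\le1$.
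\end{proof}

Let $Y\to\PP^1$ be the smooth projective curve whose function field is the algebraic closure of $\C(t)$ in $\C(Z)$. Its general points $y$ parametrise the components
$$Z_y=Z^A_y\times Z^B_y\times Z^C_y$$
of the general fibres of $Z$. Take the closures of the three families $Z^X_y$ over the preimage of $\C^*$. By Proposition \ref{prop:Z}(i), above each $P\in\Gamma$ there is a point $\tilde P\in Y$ such that
\begin{equation}\label{eq:tilde}
\ker e_X\subset Z^X_{\tilde P}\qquad(X=A,B,C).
\end{equation}
The construction of charts applies to each family $Z^X$ at $\tilde P$, and we can use a common parameter $\tau$. From now on we use these {\it product charts}. The parameter $\tau_P$ then determines a point $y_P\in Y$ near $\tilde P$, and \eqref{eq:M} splits into three separate equations, which say that $v_X(t_P)$ lies on a chosen branch of $Z^X_{y_P}$.

The solutions $(v_X,\tau)$ of the equations for one set $X$ form a manifold of dimension $|X|$. Its projection to $V_X$ has discrete general fibres, because a general solution $v_X$ lies on $Z^X_y$ for only finitely many $y$. So, for almost every member of $M$, the section $v_X$ is general in $V_X$.

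\section{The case of one large set}\label{sec:large}

In this section we assume $c>2r+6n$ and prove Theorem \ref{thm:few}.

\begin{proposition}\label{prop:linear}
For general $y\in Y$, the cones $Z^A_y$ and $Z^B_y$ are hyperplanes.
\end{proposition}

\begin{proof}
We treat $Z^A_y$. Let $E_y\subset F_A^*$ be the span of the conormal vectors at its smooth points, and let $\delta=\dim E_y$ for general $y$. The cone $Z^A_y$ is invariant under translation by the annihilator of $E_y$. If $\delta\le2$, it is thus defined by an irreducible form in at most two variables, so it is a hyperplane. We shall bound $\delta$.

Choose $D_0\subset\Gamma$ with $|D_0|=c-n$. Choose a general $z^0\in V_C$ with $e_C(z^0(P))=0$ on $D_0$, and charts for $Z^C$ centred at its values. By (C2), the solutions $(z,\tau)\in V_C\times\C^{D_0}$ of the corresponding equations form a manifold $M_C$ of dimension $c$.

For each $D\subset D_0$ with $|D|=s$, complete $z^0$ to a section $v^0$, using general sections of $V_A$ and $V_B$ that $e$ kills on $D$. Add the equations for $v_A$ and $v_B$ at the points of $D$. The resulting manifold submerses onto $M_C$. Forgetting the $\tau_P$ with $P\notin D$ maps it to the manifold $M$ of Lemma \ref{lem:id}, which has the same dimension, with discrete general fibres. By Fubini's theorem, we can therefore fix $(z,\tau)\in M_C$, with all $y_P$ general, such that the conclusions of Lemma \ref{lem:id} hold with $v_C=z$, for every $D$ and almost every admissible $(v_A,v_B)$.

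For $P\in D_0$, let $\gamma_P$ be the conormal of $Z^C_{y_P}$ at $z(t_P)$, viewed as a linear form on $V_C$. These forms are independent by (C2). They vanish at $z$, since $Z^C_{y_P}$ is a cone. In the same way we view $E_{y_P}$ as a subspace of $V_A^*$.

Let $S$ be the span of the bilinear forms
$$(x,z')\mapsto e_A(x(Q))\,e_C(z'(Q)),\qquad Q\in\Gamma,$$
on $V_A\times V_C$. The value of such a form on two monomials depends only on the sum of their exponents modulo $p$. Hence $\dim S\le|A+C|\le p-b$. Since $e_C(z)$ has no zero on $\Gamma$, evaluation at $z'=z$ maps $S$ onto $V_A^*$. Now put
$$W=S\cap\bigoplus_{P\in D_0}E_{y_P}\otimes\gamma_P.$$
All the forms in $W$ vanish for $z'=z$, so
\begin{equation}\label{eq:upper}
\dim W\le p-b-a=c+r.
\end{equation}

For $J\subset D_0$, let $W_J$ be the subspace of $W$ supported on $J$. We claim that, if $|D|=s$, then $W_D$ projects onto $E_{y_P}$ for some $P\in D$. Suppose not. For almost every $(v_A,v_B)$ and every $P\in D$, the conormal $\alpha_P$ of $Z^A_{y_P}$ at $v_A(t_P)$ then lies outside the projection of $W_D$. Apply \eqref{eq:id} with $\eta\in V_A$ and $\eta'\in V_C$. The second sum belongs to $S$. Since $q_P$ is general, the term of index $P$ in the first sum is a nonzero multiple of $\sigma_P^2\,\alpha_P\otimes\gamma_P$. The first sum is thus an element of $W_D$, and some $\sigma_P$ is nonzero. This contradiction proves the claim.

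Consequently every $J\subset D_0$ with $|J|\ge s$ has a point $P$ such that $\dim W_J=\dim W_{J\setminus\{P\}}+\delta$. Removing points one at a time we get
$$\dim W\ge\delta\,(|D_0|-s+1)=\delta\,(c-r-4n).$$
If $\delta\ge3$, then \eqref{eq:upper} gives $c\le 2r+6n$, contrary to our assumption.
\end{proof}

Let $\alpha_y$ be an equation of the hyperplane $Z^A_y$. Composing it with evaluation at $t(y)$ defines a morphism $\alpha:Y\to\PP(V_A^*)$. Define $\beta:Y\to\PP(V_B^*)$ in the same way. In the coordinates given by the monomials, \eqref{eq:tilde} reads
\begin{equation}\label{eq:points}
\alpha(\tilde P)=(P^i)_{i\in A},\qquad \beta(\tilde P)=(P^j)_{j\in B}\qquad(P\in\Gamma).
\end{equation}
In particular neither image lies in a hyperplane.

\begin{lemma}\label{lem:degree}
The line bundles $\alpha^*\mathcal O(1)$ and $\beta^*\mathcal O(1)$ have degrees at most $a+s-2$ and $b+s-2$.
\end{lemma}

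\begin{proof}
The variety $U_0\times_{\PP^1}Y$ is irreducible and finite over $U_0$, so $H$ dominates it. The fibre of $H$ over a general point $(v,y)$ is a hypersurface of $R(t,v)$. It is contained in $Z_y$, hence in $\ker\alpha_y$, and $\alpha_y(v_A)\ne0$. So it is the hyperplane $R(t,v)\cap\ker\alpha_y$.

This has two consequences. First, for $\xi\in R(t,v)$, the number
$$\alpha_y(\xi_A)/\alpha_y(v_A)$$
is a root of $f_\xi$. Second, $Z_y$ is the closure of the union over $v$ of these hyperplanes, so a general $y$ is determined by $t(y)$ and $\alpha_y$. Now $a>n$, so some interval of $A$ has two elements, and $t$ is a ratio of two coordinates of $\alpha$. Hence $\alpha$ is birational onto its image.

Take $v$ and $\xi$ as in Lemma \ref{lem:id}, with $v_A$ general in $V_A$. The section $\alpha(v_A)$ has $\deg\alpha^*\mathcal O(1)$ distinct zeros on $Y$. They have distinct images in $\PP^1$, since the pairs of points in a common fibre form a family of dimension at most one. By the general position theorem \cite[Chapter III, \S1]{ACGH}, any $a-1$ of them are linearly independent in $\PP(V_A^*)$.

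The rational function $\alpha(\xi_A)/\alpha(v_A)$ is a root of the monic polynomial $f_\xi$, so all its poles lie above $\Delta$. Thus $\alpha(\xi_A)$ vanishes at all but at most $s$ of the zeros of $\alpha(v_A)$. If there were $a+s-1$ or more zeros, we would have $\xi_A=\lambda v_A$ for a constant $\lambda$. Then \eqref{eq:gamma} would give $\theta_Q=\lambda$ for all $Q\in\Gamma$, and (C1) would give $\xi=\lambda v$. But $\varphi_P(v(t_P))=0$, because the fibres of $Z$ are cones, so all the $\sigma_P$ would vanish. This proves the bound for $\alpha$. The same argument applies to $\beta$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:few}.}
By Lemma \ref{lem:move} it is enough to prove (i), and we may assume $c>2r+6n$. Let $(\alpha_i)_{i\in A}$ and $(\beta_j)_{j\in B}$ be the coordinates of $\alpha$ and $\beta$. Suppose that $i+j=i'+j'$ in $\zp$. By \eqref{eq:points}, the section $\alpha_i\beta_j-\alpha_{i'}\beta_{j'}$ vanishes at the $p$ points $\tilde P$. By Lemma \ref{lem:degree} its line bundle has degree at most
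$$a+b+2s-4=a+b+2r+6n-2<a+b+c+r=p.$$
Hence $\alpha_i\beta_j=\alpha_{i'}\beta_{j'}$.

Translate the trio so that $0\in A\cap B$. Let $\tilde A$ and $\tilde B$ be the sets of classes of the functions $\alpha_i/\alpha_0$ and $\beta_j/\beta_0$ in the torsion-free group $\C(Y)^*/\C^*$. Let $G$ be the group they generate, written additively. By \eqref{eq:points}, the rule $f(\tilde P)=\mathrm{const}\cdot P^{h(f)}$ defines a homomorphism $h:G\to\zp$. It maps $\tilde A$ and $\tilde B$ bijectively onto $A$ and $B$. By the previous paragraph,
$$|\tilde A+\tilde B|=|A+B|\le a+b+r\le a+b+\min(a,b)-4.$$
Ruzsa \cite{Ruzsa} proved that two finite subsets of a lattice, of sizes $a$ and $b$, whose sum is not contained in a line have at least $a+b+\min(a,b)-3$ sums. Therefore $G\cong\z$. Applying Theorem \ref{thm:z} and then $h$, we find $d$ with $\ell_d(A)+\ell_d(B)\le a+b+2r+2\le p$. By Lemma \ref{lem:rect} the trio is compressed.
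\ \rule{1mm}{2mm}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:compact}}\label{sec:main}

To remove the condition on the number of intervals we use Green's removal lemma \cite[Theorem 1.5]{Green}. It states that for every $\eta>0$ there is $\eta'>0$ with this property: if three subsets of $\zp$ contain at most $\eta'p^2$ solutions of $x+y+z=0$, then all solutions can be destroyed by deleting at most $\eta p$ elements from each set.

\begin{proposition}\label{prop:dense}
Let $\varepsilon>0$ and let $p$ be large. Every trio with $r\le(1/5-\varepsilon)p$ and $a,b,c\ge r+\varepsilon p$ is compressed.
\end{proposition}

\begin{proof}
Put $\eta=\varepsilon/100$ and $L=\lceil1/\eta\rceil$, and let $\delta>0$ be small in terms of $\eta$. Write $\widehat X(u)=\sum_{x\in X}e^{2\pi iux/p}$. By Parseval's identity, at most $\delta^{-2}$ frequencies satisfy $|\widehat A(u)|\ge\delta p$. For large $p$, Dirichlet's theorem gives $d\ne0$ such that $du/p$ is within $\delta$ of an integer for all these $u$. After a dilation we may assume $d=1$.

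Let $N(j)$ be the number of representations of $j$ in $A+B+C$. Since $N(0)=0$ and $\sum_u|\widehat B(u)\widehat C(u)|\le p^2$, we have
$$N(j)\le\frac1p\sum_u|\widehat A(u)\widehat B(u)\widehat C(u)|\,|e^{2\pi iuj/p}-1|\le(2\pi|j|+2)\,\delta p^2.$$
So the three sets $X+\{0,\ldots,L\}$ contain at most $(L+1)^3(6\pi L+2)\delta p^2$ solutions of $x+y+z=0$. Each of them is a union of at most $\eta p$ intervals. By the removal lemma we obtain a trio $(A',B',C')$ with $|X\setminus X'|\le\eta p$, whose sets are unions of at most $n=\lfloor2\eta p\rfloor$ intervals.

Its deficit $r'$ is at most $r+3\eta p$. Its sets have at least $r'+96\eta p\ge r'+4n+1$ elements, and $5r'+16n<p$. By Theorem \ref{thm:few} it is compressed. Now apply Lemma \ref{lem:sub} twice, with the subtrio $(A\cap A',B\cap B',C\cap C')$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
Let $C$ be the complement of $-(A+B)$. Then $(A,B,C)$ is a trio of deficit $r\le m$, and it suffices to show that it is compressed. If $m\le c_0p-3$, use Theorem \ref{thm:gryn}, with $\max(r,0)$ in place of $m$, and then Lemma \ref{lem:rect}. Otherwise $a,b,c\ge r+\varepsilon c_0p/2$ for large $p$, and Proposition \ref{prop:dense} applies.
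\ \rule{1mm}{2mm}

\medskip

The passage to compact groups follows the method of \cite{Bilu,CR}.

\medskip

\noindent{\bf Proof of Theorem \ref{thm:compact}.}
Kneser's inequality for connected groups gives $\mu(A+B)\ge\mu(A)+\mu(B)$. Decreasing $\rho$, we may thus assume $\mu(A+B)=\mu(A)+\mu(B)+\rho$. We also assume $\mu(A)\le\mu(B)$. Then $\mu(A)+\rho<1/2$.

Let $\eta>0$ be small. Choose a compact set $C$, disjoint from $-(A+B)$, with $\mu(C)\ge1-\mu(A+B)-\eta$. The compact set $A+B+C$ misses $0$, and $G$ is an inverse limit of tori. So $G$ has a torus quotient $\mathbb T$ in which the images of $A,B,C$ lie in finite unions $A',B',C'$ of open boxes, with $0\notin A'+B'+C'$.

Take homomorphisms $\iota_p:\zp\to\mathbb T$ whose images equidistribute as $p\to\infty$. The preimages $A_p,B_p,C_p$ of $A',B',C'$ form a trio of deficit at most $(\rho+\eta+o(1))p$, to which Proposition \ref{prop:dense} applies. Note that $|A_p|+r+1=p-|B_p|-|C_p|+1$. Hence a nonzero homomorphism $\chi_p:\zp\to\mathbb R/\z$ maps $A_p$ and $B_p$ into arcs of lengths at most
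$$\mu(A)+\rho+\eta+o(1)\qquad\mbox{and}\qquad\mu(B)+\rho+\eta+o(1).$$

The first length is bounded away from $1/2$. So the normalised Fourier coefficient of $A_p$ at $\chi_p$ has modulus at least some $c_1>0$, independent of $p$ and $\eta$. Approximate the indicator function of $A'$ within $c_1/2$ in $L^1$ by a trigonometric polynomial. By equidistribution, $\chi_p=\chi\circ\iota_p$ for large $p$, with $\chi$ in a fixed finite set of characters of $\mathbb T$. Along a subsequence $\chi$ is constant and the arcs converge. Since $A'$ and $B'$ are open, $\chi$ maps them into the limiting closed arcs.

Pulling back, we obtain a nontrivial character of $G$ that maps $A$ and $B$ into arcs of lengths $\mu(A)+\rho+\eta$ and $\mu(B)+\rho+\eta$. The Fourier coefficient of $A$ at this character is bounded below independently of $\eta$. By Parseval's identity only finitely many characters can occur, so one of them serves for arbitrarily small $\eta$. It is surjective because $G$ is connected.
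\ \rule{1mm}{2mm}

\end{document}
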